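\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate,a4wide,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
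\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\uu}{\mathbf{1}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{\llbracket #1\rrbracket}

\title{A Littlewood--Paley description of solutions\\ to singular dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a general local well-posedness theorem for semilinear dispersive systems on the torus with rough Gaussian data and additive noise. The dispersion relation and the nonlinearity are general Fourier multipliers, and the main hypothesis is a resonance estimate for a single interaction. Under it, the solution is the absolutely convergent sum of its expansion in the Littlewood--Paley blocks of the noise.
\end{abstract}

\section{Introduction}

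This article concerns singular stochastic partial differential equations whose linear part is a dispersive Fourier multiplier. For parabolic equations there is a general machine. One checks a power counting condition, and the theory of \emph{regularity structures} \cite{Hai14,BHZ19,CH16,BCCH21} returns a local solution. \emph{Paracontrolled distributions} \cite{GIP15} approach the same equations through Littlewood--Paley theory. Martin and Perkowski \cite{MP20} connected the two by describing modelled distributions in terms of paraproducts, and this correspondence was developed further in \cite{BH21,BM26}. One of the reasons given in \cite{MP20} is that a description in frequency suits Fourier multipliers better than a description in space. The multipliers for which this matters most are the propagators $e^{-\ii t\omega(D)}$. They do not smooth, they are in general unbounded on H\"older spaces, and they move singularities, so that local expansions are of no use.

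For such operators the theory has advanced one equation at a time, starting from the work of Bourgain \cite{Bou96} and of Burq and Tzvetkov \cite{BT08}. Paracontrolled methods were brought to wave equations in \cite{GKO24,BDNY24}, and the independence of different frequency blocks was exploited in \cite{Bri21,DNY24}. The closest result to ours is the theory of \emph{random tensors} of Deng, Nahmod and Yue \cite{DNY22}. It solves the Wick ordered Schr\"odinger equation of degree $p$ for Gaussian data of every regularity above $-1/(p-1)$, which is the whole range that is subcritical for their \emph{probabilistic scaling}. In \cite[Section 1]{DNY23} they point out that no similar result had been obtained for general dispersion relations. The recent work \cite{WYZZ26} on the fractional Schr\"odinger equation shows how much has to be rebuilt when $\omega$ changes.

Here we prove a theorem in which the dispersion relation and the nonlinearity are part of the input. We consider systems
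\begin{align}\label{eq:intro}
\ii\partial_t u=\omega(D)u+\cN(u)+\partial_t W\qquad\text{on }[0,T]\times\TT^d,
\end{align}
where $\omega$ is real and $\cN$ is a translation invariant polynomial with bounded, possibly non-local, multilinear symbols. The datum $u(0)$ and the Wiener process $W$ are Gaussian, with Fourier coefficients of size at most $\jb{k}^{-\alpha}$. Their regularity is thus just below $\alpha-d/2$. Besides mild structural assumptions (Assumption~\ref{ass:main}) we impose the \emph{vertex condition} of Definition~\ref{def:vertex}. This is a finite list of deterministic counting inequalities, each of which involves one copy of $\cN$. Higher Picard iterates do not enter. In Theorem~\ref{thm:main} we show the following.

\begin{theorem*}
Suppose that the vertex condition holds with an exponent $\beta<\alpha$. Then, almost surely and for a positive time, the expansion of the solution to \eqref{eq:intro} in the Littlewood--Paley blocks of $(u(0),W)$ converges absolutely. In particular the smooth solutions with frequency truncated data and noise exist on a common time interval and converge there.
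\end{theorem*}

Local well-posedness is thereby reduced to counting lattice points. We do the counting for three families of equations of degree $p$, in every dimension. The regularities that we reach are
\begin{enumerate}[(a)]
\item $\alpha-\frac d2>-\min\{\frac1{p-1},\frac d4\}$ for renormalised Schr\"odinger equations with $\omega(k)=\sum_i\theta_ik_i^2$ of any signature and with local or non-local nonlinearity;
\item $\alpha-\frac d2>-\frac{\min\{\fa-1,1\}}{2(p-1)}$ for the same nonlinearities and any convex dispersion relation with Hessian comparable to $\jb{k}^{\fa-2}$, where $\fa>1$;
\item $\alpha-\frac d2>-\frac1{2(p-1)}$ for first order systems of waves with distinct speeds.
\end{enumerate}
For dispersion of order $\fa$ the scaling heuristic of \cite{DNY22} gives the critical exponent $-\fa/(2(p-1))$. So (c), and (a) when $d(p-1)\ge4$, cover the full subcritical range. In particular we obtain a short proof of the local theory of \cite{DNY22}, up to a time dependent phase when $p\geq5$ (Corollary~\ref{cor:wick}). For the cubic equation on $\TT^2$ with $\omega=|k|^\fa$ and data of Gibbs regularity, (b) gives local solutions for $\fa>5/3$. The range in \cite{WYZZ26}, where invariance of the measure is also proved, is $\fa>29/15$.

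We share with \cite{MP20} the point of view but not the tools. There is no ansatz for the solution, and no diagram is estimated. The only quantity that we propagate is the norm of the linearised equation on $L^2$. It controls the derivative of the solution with respect to the noise. A product of solutions that oscillates at frequency $q$ must depend on noise of frequency at least about $|q|$, so the Gaussian Poincar\'e inequality gains a factor $\jb q^{-\alpha}$. Applying it to one factor after the other bounds the linearised equation in terms of a single vertex. This circle of estimates loses a power of the order of the expansion, and a Newton scheme absorbs the loss.

The use of a Poincar\'e inequality in place of diagrams comes from the parabolic works \cite{LOTT24,HS24}. Measuring a vertex by the operator norms of its flattenings is the idea of \cite{DNY22}. For the non-commutative Khintchine inequality in dispersive problems see \cite{Kan25,Her25} and the references there. Doubling the order while shrinking a radius of convergence is classical \cite{Mos66}.

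The vertex condition is sufficient, and we do not claim that it is necessary. It sees only the absolute values of the symbols, and it forces the linearised equation to be bounded. It therefore does not reach equations that rely on further cancellations or counterterms, such as the one in \cite{BDNY24}, and in (b) it stops short of the scaling exponent.

\subsubsection*{Structure of this article}

Section~\ref{sec:background} sets up the equations and recalls four facts from Gaussian analysis. Section~\ref{sec:vertex} introduces the vertex condition and the norms that we work with. The main theorem is stated and proved in Section~\ref{sec:main}. The examples are treated in Section~\ref{sec:examples}.

\subsection*{Notation}

We write $a\lesssim b$ for $a\le Cb$, and $\jb k=(1+|k|^2)^{1/2}$, $\TT=\RR/2\pi\ZZ$, $\NN=\{0,1,\dots\}$. The letters $J,K,L,M,N$ denote numbers in $2^{\NN}$. The relation $k\sim N$ means $N/2<|k|\le N$ if $N>1$, and $|k|\le1$ if $N=1$. The Littlewood--Paley block $\Delta_N$ is the projection onto the spatial frequencies $k\sim N$. Multi-indices $\mu$ have finite support, $|\mu|$ is the sum of their entries, and $\epsilon_j$ is the $j$-th unit multi-index.

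\section{Background}\label{sec:background}

\subsection{Dispersive systems}

A \emph{mode} is a pair $x=(k,\iota)\in\XX=\ZZ^d\times\{1,\dots,\nu\}$ of a frequency and a component. In Fourier variables the equation reads
\begin{align}\label{eq:main}
\begin{split}
\ii\,\dd u_x&=\Big(\omega_xu_x+\sum_{r=2}^p\lambda_r\,\cN_r(u)_x\Big)\dd t+\dd W_x,\\
\cN_r(u)_{x_0}&=\sum_{x_1,\dots,x_r}m_r(x_0,\dots,x_r)\,u_{x_1}\cdots u_{x_r}.
\end{split}
\end{align}
Here $\omega_x\in\RR$ and $\lambda_r\in\CC$. The symbol $m_r$ is bounded and symmetric in $x_1,\dots,x_r$. An equation that contains $\bar u$ takes this form once $\bar u$ is treated as a further component.

\begin{assumption}\label{ass:main}\leavevmode
\begin{enumerate}[(i)]
\item \emph{(Noise)} The datum $u(0)$ and the Wiener process $W$ are independent, centred, Gaussian and stationary in space, and $\EE|u_x(0)|^2+\EE|W_x(1)|^2\lesssim\jb k^{-2\alpha}$.
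\item \emph{(Symmetry)} There are $\fn\in\NN$ and charges $c_\iota\in\ZZ/\fn\ZZ$ with the following properties. If $|\theta|=1$ and $\theta^\fn=1$, then multiplying the component $\iota$ by $\theta^{c_\iota}$ for all $\iota$ preserves the laws of $u(0)$ and $W$. With $[x]:=(k,c_\iota)$, the symbol $m_r$ vanishes unless
\[ [x_0]=[x_1]+\dots+[x_r]\neq0 .\]
\item \emph{(Tameness)} For fixed components, $\omega$ and $m_r$ are restrictions to the lattice of functions that are definable in the real exponential field.
\end{enumerate}
\end{assumption}

Part (ii) holds for odd nonlinearities ($\fn=2$), for nonlinearities with mean zero ($\fn=1$) and for gauge invariant ones with circular noise ($\fn=0$). Part (iii) allows any finite formula built from algebraic operations, real powers, $\exp$, $\log$ and case distinctions. We use it only through the following fact: any $S\ge2$ sets from a fixed definable family of subsets of $\RR^d$ generate a partition into at most $S^C$ atoms. Indeed, the real exponential field is o-minimal \cite{Wil96}, and so its definable families have the Vapnik--Chervonenkis property \cite[Chapter 5]{vdD98}.

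\begin{definition}\label{def:expansion}
Replace $(u(0),W)$ by $\sum_Nz_N\Delta_N(u(0),W)$ and solve the Duhamel form of \eqref{eq:main} as a formal power series $\sum_\mu z^\mu u_\mu$ in the variables $z_N$. We call $\sum_\mu u_\mu$ the \emph{Littlewood--Paley expansion} of the solution.
\end{definition}

Each $u_\mu$ is obtained from finitely many modes by finitely many integrations. It is continuous in time, a trigonometric polynomial in space, and a polynomial in $\lambda$.

\subsection{Gaussian analysis}

\begin{lemma}\label{lem:gauss}
Let $g,g'$ be independent standard Gaussian vectors in a finite dimensional real space, let $F$ be a polynomial with values in a Banach space, and let $\varrho\ge2$. The following hold with absolute constants.
\begin{enumerate}[(i)]
\item \emph{(Poincar\'e inequality, \cite[Theorem 2.2]{Pis86})} $\|F(g)-\EE F(g)\|_{L^\varrho}\le\frac\pi2\|\nabla F(g)\cdot g'\|_{L^\varrho}$.
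\item \emph{(Khintchine inequalities, \cite[Theorem 4.1.1]{Tro15})} For matrices $X_e$ with at most $D$ rows and columns,
\[
\Big\|\sum_eg_eX_e\Big\|_{L^\varrho}\lesssim\sqrt{\varrho+\log D}\,\max\Big\{\Big\|\sum_eX_eX_e^*\Big\|,\Big\|\sum_eX_e^*X_e\Big\|\Big\}^{1/2}.
\]
For vectors $X_e$ in a Hilbert space the bound is $\sqrt\varrho\,(\sum_e\|X_e\|^2)^{1/2}$.
\item \emph{(Covariance identity, \cite{BGH01})} For scalar polynomials $F,G$ with $\EE G(g)=0$,
\[
\EE[F(g)G(g)]=\int_0^1\EE\big[\nabla F(g)\cdot\nabla G(\theta g+\sqrt{1-\theta^2}g')\big]\dd\theta .
\]
\item \emph{(Carbery--Wright inequality, \cite[Theorem 8]{CW01})} If $F$ has degree at most $h\ge 1$ and $\PP(\|F(g)\|\le a)\ge\theta$, then $\|F(g)\|_{L^\varrho}\le(C\varrho h/\theta)^h a$.
\end{enumerate}
\end{lemma}

\section{Vertices and Littlewood--Paley coefficients}\label{sec:vertex}

\subsubsection*{The vertex condition}

We regard $m_r$ as a tensor with \emph{legs} $0,\dots,r$. Its resonance function and its frequency transfers are
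\[
\Omega=\omega_{x_0}-\omega_{x_1}-\dots-\omega_{x_r},\qquad q_a=k_0-k_1-\dots-k_{a-1}\quad(a\ge2).
\]
On the support of $m_r$ we also have $q_a=k_a+\dots+k_r$.

Consider first a quadratic equation, linearised around a Gaussian field with coefficients of size $\jb k^{-\beta}$. We get a random matrix from leg $1$ to leg $0$, with the field on leg $2$. Integration in time localises $\Omega$. By Lemma~\ref{lem:gauss}(ii) the natural requirement is that the rows and columns have bounded variance:
\begin{align}\label{eq:quadratic}
\sup_{\tau,x_0}\sum_{x_1,x_2}|m_2|^2\jb{k_2}^{-2\beta}\uu_{|\Omega-\tau|\le1}+\sup_{\tau,x_1}\sum_{x_0,x_2}|m_2|^2\jb{k_2}^{-2\beta}\uu_{|\Omega-\tau|\le1}<\infty .
\end{align}
The two terms arise from grouping leg $2$ with leg $1$ or with leg $0$. In higher degree we shall open the legs one after the other, and leg $a$ will receive the weight $\jb{q_a}^{-\beta}$. When $q_a=0$ the remaining factors may have a non-zero expectation. This is a covariance, which opens two legs at once and starts a new group. The next definition records the possible outcomes.

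\begin{definition}
A partition $\cP$ of $\{0,\dots,l\}$ is \emph{admissible} if it consists of two blocks $I_0\ni0$ and $I_1\ni1$ whose union is an initial segment, and of any number of intervals with at least two elements each, called \emph{loops}. Let $\uu_\cP$ be the indicator of the condition that $[x_0]=[x_1]+\dots+[x_{a-1}]$ whenever $a$ is the first element of a loop. For $2\le a\le l$ set
\[
\beta_a=\begin{cases}2\beta-d/2&\text{if $a$ is the second element of a loop,}\\ \beta&\text{otherwise.}\end{cases}
\]
For a tensor $E$ with legs $0,\dots,l$ let
\[
\|E\|_\cP=\sup\Big\{\Big|\sum_{x_0,\dots,x_l}E(x_0,\dots,x_l)\prod_{I\in\cP}\phi_I\big((x_a)_{a\in I}\big)\Big|\,:\,\|\phi_I\|_{\ell^2}\le1\Big\}.
\]
\end{definition}

If $\cP$ has no loops, then $\|E\|_\cP$ is the norm of $E$ as an operator from the legs $I_1$ to the legs $I_0$.

\begin{definition}\label{def:vertex}
Let $\beta\ge0$, and $\beta\ge d/4$ if $p\ge3$. The \emph{vertex condition with exponent $\beta$} holds if for all $2\le r\le p$ and all admissible partitions $\cP$ of $\{0,\dots,r\}$
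\begin{align}\label{eq:vertex}
\sup_{\tau\in\RR}\Big\||m_r|\,\uu_\cP\,\uu_{|\Omega-\tau|\le1}\prod_{a=2}^r\jb{q_a}^{-\beta_a}\Big\|_\cP<\infty .
\end{align}
\end{definition}

For $p=2$ this is exactly \eqref{eq:quadratic}.

Until the end of Section~\ref{sec:main} we suppose that Assumption~\ref{ass:main} and the vertex condition hold, with $\beta<\alpha$. We fix $s<\alpha-d/2$ and $\Lambda\ge1$. Then we choose $\kappa\in(0,1/8)$ so small that
\[
\gamma:=\alpha-\kappa>\max\{\beta+\kappa,\,s+d/2\},\qquad\text{and put}\qquad\delta=\frac{\kappa}{20d},\quad b=\frac12+2\delta .
\]
The exponents $\gamma_a$ are formed from $\gamma$ as the $\beta_a$ are from $\beta$, so that $\gamma_a\ge\beta_a+\kappa$. Constants may depend on all these data, but not on $T\in(0,1]$.

\subsubsection*{The Duhamel map}

We place time on the circle $\TT=[-\pi,\pi)$ and work in $\cH=\ell^2(\XX;H^b(\TT))$. An orthonormal basis is given by the vectors $e_\xi$, $\xi=(x,\tau)\in\XX\times\ZZ$, where $e_\xi$ is the function $\jb\tau^{-b}e^{\ii\tau t}$ in the mode $x$. Let $P_L$ be the projection onto $|k|,|\tau|\le L$, and let $\cH_0\subset\cH$ consist of the vectors with finitely many modes.

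Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$ and set $\cI F(t)=-\ii\chi(t)\int_0^t\chi(t'/T)F(t')\dd t'$. The standard time localisation and Duhamel estimates \cite[Lemma 2.11, Proposition 2.12]{Tao06} give
\begin{align}\label{eq:duhamel}
\|\cI F\|_{H^{b+\delta}}\lesssim T^\delta\|F\|_{H^{4\delta-1/2}}.
\end{align}
We take $W$ to be two-sided. On $[0,T]$, equation \eqref{eq:main} for $v_x=e^{\ii t\omega_x}u_x$ agrees with
\begin{align}\label{eq:fixed}
v=Z+\cB(v),\qquad\cB(v)=\sum_{r=2}^p\lambda_rB_r(v,\dots,v),
\end{align}
where
\begin{align*}
Z_x(t)&=u_x(0)-\ii\chi(t)\int_0^te^{\ii t'\omega_x}\dd W_x(t'),\\
B_r(v^1,\dots,v^r)_{x_0}&=\sum_{x_1,\dots,x_r}m_r\,\cI\big(\chi e^{\ii t\Omega}v^1_{x_1}\cdots v^r_{x_r}\big).
\end{align*}
We identify $B_r$ with its tensor in the basis $(e_\xi)$. For $\mathbf N=(N_2,N_3,\dots)$ we write $\uu_{\mathbf N}$ for the indicator of $q_2\sim N_2,\ q_3\sim N_3,\dots$

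\begin{lemma}\label{lem:vertex}
For every admissible partition $\cP$ of $\{0,\dots,r\}$ and all $\mathbf N=(N_2,\dots,N_r)$,
\[
\Big\|\uu_\cP\uu_{\mathbf N}B_r\prod_{a=0}^r\jb{\tau_a}^\delta\Big\|_\cP\lesssim T^\delta\prod_{a=2}^rN_a^{\gamma_a-\delta}.
\]
\end{lemma}

\begin{proof}
The operator $\cI$ acts on the index $\tau_0$ only. By \eqref{eq:duhamel} it is therefore enough to bound, without the factor $T^\delta$, the tensor
\[
\uu_\cP\uu_{\mathbf N}|m_r|\,|\hat\chi(\tau_0-\tau_1-\dots-\tau_r-\Omega)|\,\jb{\tau_0}^{4\delta-1/2}\prod_{a=1}^r\jb{\tau_a}^{-1/2-\delta}.
\]
Put $Q=N_2\cdots N_r$ and consider first $|\tau_0|\le Q^{4d}$. For fixed $\tau_0,\dots,\tau_r$ we sum over the modes, using \eqref{eq:vertex} and the decay of $\hat\chi$. We then sum over the $\tau_a$ by the Cauchy--Schwarz inequality in each block. This gives $Q^{16d\delta}\prod_aN_a^{\beta_a}$, which suffices as $17d\delta\le\kappa$.

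For $|\tau_0|>Q^{4d}$ we fix the modes first. The remaining tensor in $\tau_0,\dots,\tau_r$ has $\ell^2$ norm $\lesssim(Q^{4d})^{4\delta-1/2}\le Q^{-d}$. There are $\lesssim Q^d$ choices of $k_2,\dots,k_r$, and for each of them $k_0$ and $k_1$ determine each other. So this part is $\lesssim1$.
\end{proof}

\subsubsection*{Splitting the noise}

Brownian paths do not lie in $H^b$, so we refine the blocks $\Delta_NZ$ in time. The pieces are indexed by \emph{letters} $j=(i,h)\in\NN^2$, and we write $|j|=i+h$. By the \emph{symmetries} we mean the spatial translations and the rotations in Assumption~\ref{ass:main}(ii).

\begin{lemma}\label{lem:split}
There are independent Gaussian vectors $Z_j\in\cH_0$ such that $\Delta_{2^i}Z=\sum_hZ_{(i,h)}$ in $L^2$ and such that the following holds for every set $S=-S\subseteq\ZZ^d$. The restriction $\uu_SZ_j$ is independent of $\uu_{S^c}Z_j$, and its law is invariant under the symmetries. Moreover $\uu_SZ_j=U_{j,S}\,g$ for a standard Gaussian vector $g$ in $\RR^D$ and a linear map $U_{j,S}\colon\CC^D\to\cH$, with
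\[
D\lesssim2^{di+3h},\qquad\|U_{j,S}\|\lesssim2^{-\alpha i-h}.
\]
\end{lemma}

\begin{proof}
By stationarity the restrictions of $Z$ to different pairs $\pm k$ are independent. The Cameron--Martin space of such a restriction embeds into $H^1(\TT;\CC^{2\nu})$ with norm $\lesssim\jb k^{-\alpha}$. Since $1-b\ge1/3$, the $n$-th singular value of its embedding into $\cH$ is at most $C\jb k^{-\alpha}n^{-1/3}$. Split the Cameron--Martin space orthogonally according to the singular values in $C\jb k^{-\alpha}(2^{-h-1},2^{-h}]$. The $h$-th subspace has dimension at most $2^{3h+3}$. It is preserved by the symmetries, because these act isometrically on both spaces. Let $Z_{(i,h)}$ be the sum over $k\sim2^i$ of the corresponding components of $Z$.
\end{proof}

\subsubsection*{The norms $\nn{\cdot}$}

A \emph{polynomial of degree $l$} is a map $F(f)=\tilde F(f,\dots,f)$ from $\cH_0$ to a Banach space, where $\tilde F$ is symmetric, complex $l$-linear, and continuous on every finite set of modes. Its derivative $DF$ is an operator valued polynomial of degree $l-1$. Its \emph{coefficients} $F_\mu$ are the random variables defined by
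\[
F\Big(\sum_jz_jZ_j\Big)=\sum_{|\mu|=l}z^\mu F_\mu .
\]
Let $f_1,\dots,f_l$ be supported on single modes $x_1,\dots,x_l$. We say that $F$ has \emph{frequency above $R$} if $\tilde F(f_1,\dots,f_l)=0$ unless $|k_1+\dots+k_l|>R$. An $\cH$-valued polynomial $y$ of degree $l\ge1$ is a \emph{field} if $\tilde y(f_1,\dots,f_l)$ is supported on the modes with $[x]=[x_1]+\dots+[x_l]$ and, in case $l\geq2$, has no component with $[x]=0$.

The identity is a field, and $B_r$ and $P_L$ map fields to fields. The component of $y_\mu$ in the mode $x$ transforms under the symmetries by the character $[x]$. Hence
\begin{align}\label{eq:centred}
\EE y_\mu=0\qquad\text{for every field $y$.}
\end{align}

Our norms depend on an integer $n\geq 1$, a threshold $M$, and weights
\[
0<w_j\le C_w2^{\kappa|j|},
\]
where $C_w$ is a constant that will be chosen in terms of $\kappa$. We call the letters with $2^{|j|}<M$ \emph{frozen} and the others \emph{free}. We condition on the frozen $Z_j$, and suppose that their values satisfy
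\begin{align}\label{eq:frozen}
\sum_{j\text{ frozen}}\|Z_j\|_\cH\le M^{d+1}.
\end{align}
Until the proof of the main theorem, all expectations refer to the free letters. The symbol $\Theta$ stands for a quantity $C(nM)^C$, where $C$ may change from line to line but depends neither on $n,M,w$ nor on the frozen values.

\begin{definition}
For a polynomial $F$ of degree $l\le n$ let
\[
\nn F=\sum_\mu w^\mu\|F_\mu\|_{L^{2n/l}}.
\]
For $l=0$ this is $\|F\|$. For a sum of polynomials of different degrees we add the norms.
\end{definition}

The exponents are chosen so that H\"older's inequality gives $\nn{FG}\le\nn F\nn G$ for every contractive bilinear product of total degree at most $n$. The polynomials below also depend polynomially on $\lambda$. We treat the $\lambda_r$ as indeterminates. Every sum over $\mu$ is understood to run also over the monomials in $\lambda$, with weight $\Lambda$ for each factor, and we do not display this.

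Put $S_N=\{|k|\ge N/(2n)\}$ if $N\ge2nM$, and $S_N=\ZZ^d$ otherwise. Write $U_{j,N}=U_{j,S_N}$, and let $V_{j,N}=\sum_eU_{j,N}e\otimes U_{j,N}e$, where $e$ runs over the standard basis. The Hilbert--Schmidt norm of $V_{j,N}$ is $\lesssim2^{(d/2-2\alpha)i-h/2}$. Summing geometric series gives
\begin{align}\label{eq:sums}
\sum_jw_j\|U_{j,N}\|\le\Theta N^{-\gamma},\qquad\sum_jw_j^2\|V_{j,N}\|_{\mathrm{HS}}\le\Theta N^{d/2-2\gamma}.
\end{align}
The second bound needs $\gamma>d/4$ and is used only if $p\ge3$.

\begin{lemma}\label{lem:poincare}
Let $F$ be a polynomial of degree $1\le l\le n$. If $N\ge2nM$, assume that $F$ has frequency above $N/2$. Then
\begin{align}\label{eq:poincare}
\nn F\le\frac\pi2\sum_{j\ \mathrm{free}}w_j\nn{DF[\uu_{S_N}Z_j']}+\uu_{N<2nM}\Big(\sum_{j\ \mathrm{frozen}}w_j\nn{DF[Z_j]}+\sideset{}{'}\sum_\mu w^\mu\|\EE F_\mu\|\Big).
\end{align}
Here the $Z'_j$ are independent copies of the $Z_j$, all moments have the exponent $2n/l$, and $\sum'$ runs over the $\mu$ without frozen letters. Moreover, if $N\ge2nM$ and $\EE_N$ denotes the expectation over the variables $\uu_{S_N}Z_j$, then $\EE_NF_\mu=0$.
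\end{lemma}

\begin{proof}
The derivative of $F_\mu$ with respect to $Z_j$ is $(DF)_{\mu-\epsilon_j}$. Let $N\ge2nM$. Then $S_N$ contains no frequency of a frozen letter. Expand $F_\mu$ in modes. By translation invariance, $\EE_N$ retains only the terms in which the frequencies from $S_N$ add up to zero. The other frequencies have a sum of length less than $N/2$. Thus $\EE_NF_\mu=0$, and Lemma~\ref{lem:gauss}(i) gives the claim.

Let $N<2nM$. If $\mu$ contains a frozen letter $j$, we use Euler's identity $\mu_jF_\mu=(DF)_{\mu-\epsilon_j}[Z_j]$. Otherwise we apply Lemma~\ref{lem:gauss}(i) in all free letters.
\end{proof}

As a first consequence, a field is controlled by its derivative.

\begin{lemma}\label{lem:field}
For every field $y$ of degree at most $n$,
\[
\nn y_{C(\TT;H^s)}\le\Theta\nn{Dy},\qquad\nn{P_Ly}_{\cH}\le\Theta L^{d+1}\nn{Dy},
\]
where $Dy$ is measured in the operator norm on $\cH$.
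\end{lemma}

\begin{proof}
Let $R\colon\CC^D\to\cH$ be linear. The Gaussian process $X=(Rg)_x$ satisfies $\EE|X(t)|^2\lesssim\|R\|^2$ and $\EE|X(t)-X(t')|^2\lesssim|t-t'|^{4\delta}\|R\|^2$. Kolmogorov's criterion gives $\|\sup_t|X(t)|\|_{L^\varrho}\lesssim\sqrt\varrho\|R\|$. Now apply \eqref{eq:poincare} to $\Delta_Ny$, which has $\lesssim N^d$ modes, and take $R=(Dy)_\mu U_{j,N}$. The last sum in \eqref{eq:poincare} vanishes by \eqref{eq:centred}. With \eqref{eq:frozen} and \eqref{eq:sums} we get
\[
\nn{\Delta_Ny}_{C(\TT;\ell^2)}\le\Theta N^{d/2-\gamma}\nn{Dy}.
\]
Both bounds follow by summing over $N$, since $s<\gamma-d/2$ and $\|P_Lf\|_\cH\lesssim L\|f\|_{C(\TT;\ell^2)}$.
\end{proof}

\section{Controlling the solution via a single vertex}\label{sec:main}

We can now state the main result. Let $u^J$ denote the solution of \eqref{eq:main} with the datum and the noise truncated to $|k|\le J$.

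\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass:main} holds and that the vertex condition holds with an exponent $\beta<\alpha$. Let $s<\alpha-d/2$ and $\Lambda\geq 1$. Then there are $\rho>0$ and an almost surely positive random time $T$ such that the Littlewood--Paley expansion satisfies
\begin{align}\label{eq:theorem}
\sum_\mu\ \prod_N(2N^\rho)^{\mu_N}\sup_{|\lambda_2|,\dots,|\lambda_p|\le\Lambda}\|u_\mu\|_{C([0,T];H^s)}<\infty\qquad\text{almost surely.}
\end{align}
All the solutions $u^J$ exist on $[0,T]$ and are smooth in space. They converge to $u=\sum_\mu u_\mu$ in $C([0,T];H^s)$ at the rate $J^{-\rho}$, uniformly in $|\lambda_r|\le\Lambda$.
\end{theorem}

The proof has three parts. We first bound the linearised equation by the derivatives of the fields that enter it. We then show that a small bound up to order $n/2$ implies a polynomial bound up to order $n$. Finally we iterate this.

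\subsubsection*{The linearised equation}

\begin{proposition}\label{prop:linear}
Let $y_2,\dots,y_r$ be fields of total degree at most $n$. Then, in the operator norm on $\cH$,
\begin{align}\label{eq:linear}
\nn{B_r(\,\cdot\,,y_2,\dots,y_r)}\le\Theta\,T^\delta\prod_{a=2}^r\nn{Dy_a}.
\end{align}
If $P_Ly_2=0$, the bound holds with an additional factor $L^{-\delta/2}$. If $y_2$ is replaced by a constant basis vector $e_\xi$ in the range of $P_L$, it holds with $L^C$ in place of $\nn{Dy_2}$.
\end{proposition}

\begin{proof}
\emph{Step 1: truncation.} For $K\ge2$ let $B^{\le K}$ be the restriction of $B_r$ to the entries with
\[
|k_2|,\dots,|k_r|,|\tau_0|,\dots,|\tau_r|\le K.
\]
Put $B^K=B^{\le K}-B^{\le K/2}$, with the convention $B^{\le1}=0$. This tensor is symmetric in the legs $2,\dots,r$. For $K>2$ it is a telescoping sum of $2r$ terms. Each term arises from $B_r$ by projections on single legs, one of which forces $|\tau_a|>K/2$ for some $a$, or $|k_a|>K/2$ for some $a\ge2$. In the second case $\max_aN_a\gtrsim K$, because $k_a=q_a-q_{a+1}$. Lemma~\ref{lem:vertex} thus gives
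\begin{align}\label{eq:BK}
\|\uu_\cP\uu_{\mathbf N}B^K\|_\cP\lesssim T^\delta K^{-\delta}\prod_{a=2}^rN_a^{\gamma_a}.
\end{align}
We shall prove the first and the last assertion for $B^K$, with an additional factor $K^{-\delta}(\log K)^C$. Summation over $K$ then gives all three, since only $K>L$ contributes when $P_Ly_2=0$.

\medskip\noindent
\emph{Step 2: reduction to a finite tensor.} The frequencies $k_0$ and $k_1$ are still unbounded, while Lemma~\ref{lem:gauss}(ii) depends on the dimension. For particular dispersion relations this difficulty is handled in \cite{DNY22,WYZZ26}. Here we use tameness.

Let $\Pi_k$ restrict leg $0$ to $|k_0-k|\le K$. Since $|k_0-k_1|\le rK$, almost orthogonality gives
\[
\|B^K(\,\cdot\,,f_2,\dots,f_r)\|\lesssim\sup_{k\in\ZZ^d}\|\Pi_kB^K(\,\cdot\,,f_2,\dots,f_r)\| .
\]
Index the at most $K^C$ entries of $\Pi_kB^K$ by $k_0-k$, $k_1-k$ and the remaining variables. An entry depends on $k$ only through $m_r\,\Phi(\Omega+\tau_1+\dots+\tau_r)$, where $\Phi(\theta)$ is a coordinate of $\cI(\chi e^{\ii t\theta})$. By \eqref{eq:duhamel} we have $|\Phi(\theta)|\lesssim T^\delta\jb\theta^{-1/4}$ and $|\Phi'|\lesssim T^\delta$.

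Let $R$ be a large power of $K$. Call two values of $k$ equivalent if, for every entry, they satisfy the same inequalities from the list
\[
\Omega\le z/R,\qquad\operatorname{Re}m_r\le z/R,\qquad\operatorname{Im}m_r\le z/R\qquad(z\in\ZZ,\ |z|\le R^2).
\]
For equivalent values the two $\Omega$ either differ by at most $1/R$ or both have modulus at least $R$. The entries therefore differ by $\lesssim T^\delta R^{-1/4}$. By tameness there are at most $(KR)^C$ classes. Choose one $k$ in each, and let $\Pi$ restrict $k_0$ to the union of the corresponding balls. Then
\[
\|B^K(\,\cdot\,,f_2,\dots,f_r)\|\lesssim\|\Pi B^K(\,\cdot\,,f_2,\dots,f_r)\|+T^\delta K^CR^{-1/4}\prod_a\|P_Kf_a\| .
\]
We take the $f_a$ to be coefficients of the $y_a$, or $e_\xi$. By Lemma~\ref{lem:field} the last term is acceptable if $R$ is a sufficiently large fixed power of $K$. It remains to treat $E=T^{-\delta}K^\delta\,\Pi B^K$, a tensor with at most $K^C$ entries.

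\medskip\noindent
\emph{Step 3: the induction.} Let $1\le l\le r$, let $\cP$ be an admissible partition of $\{0,\dots,l\}$, and let $\mathbf N=(N_2,\dots,N_{l+1})$. Insert fields $y_{l+1},\dots,y_r$ into the last legs of $E$ and consider
\[
F=\uu_\cP\uu_{\mathbf N}\,E(\,\cdot\,,\dots,\,\cdot\,,y_{l+1},\dots,y_r).
\]
This is a polynomial whose values are tensors with legs $0,\dots,l$. Both indicators involve these legs only. If $\cP$ has no loops, we define $\nn F_\cP$ from the norm $\|\cdot\|_\cP$. If $\cP$ has loops, we replace $\|F_\mu\|_{L^\varrho}$ in the definition by a weaker quantity. We pair $F_\mu$ with \emph{deterministic} unit vectors $\phi_I$ on all blocks except the last loop, take the $L^\varrho(\ell^2)$ norm of the resulting vector, and then take the supremum over the $\phi_I$. The proof of Lemma~\ref{lem:poincare} applies to each choice of the $\phi_I$, so \eqref{eq:poincare} holds for this norm too. We claim that
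\begin{align}\label{eq:claim}
\nn F_\cP\le\Theta(\log K)^C\prod_{a=2}^lN_a^{\gamma_a}\prod_{a>l}\nn{Dy_a}.
\end{align}
Only $N_a\lesssim K$ occur, so a sum over any $N_a$ costs a factor $\log K$. The case $l=1$ is therefore what we need. The case $l=r$ is \eqref{eq:BK}, and we argue by downward induction on $l$.

Since the $y_a$ are fields, $q_{l+1}$ is the total frequency of the arguments of $F$. So we may apply \eqref{eq:poincare} with $N=N_{l+1}$. By the symmetry of $E$,
\[
DF[f]=\sum_{a>l}\sum_{N_{l+2}}F^a\big[Dy_a[f]\big].
\]
Here $F^a$ is the tensor with legs $0,\dots,l+1$ that is formed like $F$, but without $y_a$ and with the restriction $q_{l+2}\sim N_{l+2}$. The bracket denotes insertion into leg $l+1$. Let $\cP'$ arise from $\cP$ by adding $l+1$ to the last loop, or to either of $I_0,I_1$ if there are no loops. Then $\uu_{\cP'}=\uu_\cP$ and $\gamma_{l+1}=\gamma$, and the induction hypothesis applies to $F^a$ and $\cP'$. We treat the three terms of \eqref{eq:poincare} in turn.

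\emph{Free letters.} Expand $DF$ into products of coefficients and condition on $Z$. A typical term is
\[
\sum_eg'_e\,F^a_{\mu'}\big[(Dy_a)_{\mu''}U_{j,N}e\big].
\]
If $\cP$ has no loops, this is a Gaussian matrix series. The two quantities in Lemma~\ref{lem:gauss}(ii) are the operator norms obtained by grouping the index $e$ with $I_0$ or with $I_1$. They are at most
\[
\max_{\cP'}\|F^a_{\mu'}\|_{\cP'}\,\|(Dy_a)_{\mu''}\|\,\|U_{j,N}\|.
\]
If $\cP$ has loops, we use the Hilbert space version, which groups $e$ with the last loop. In both cases H\"older's inequality and \eqref{eq:sums} bound the first term of \eqref{eq:poincare} by
\begin{align}\label{eq:free}
\Theta\,(\log K)\,N_{l+1}^{-\gamma}\sum_{a,N_{l+2},\cP'}\nn{F^a}_{\cP'}\nn{Dy_a}.
\end{align}
The factor $N_{l+1}^{-\gamma}$ cancels the factor $N_{l+1}^{\gamma}$ from the induction hypothesis.

\emph{Frozen letters.} Inserting a vector into leg $l+1$ costs at most its norm. As $N_{l+1}<2nM$ in this term, \eqref{eq:frozen} leads to the bound \eqref{eq:free} again.

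\emph{Expectations.} Let $\mu$ have no frozen letters. If $l=r-1$, then $\EE F_\mu=0$ by \eqref{eq:centred}. Let $l\le r-2$. By symmetry, $\EE F_\mu$ is supported where $[x_0]=[x_1]+\dots+[x_l]$. We may therefore replace $\uu_\cP$ by $\uu_{\cP''}$, where $\cP''$ is $\cP$ together with the new loop $\{l+1,l+2\}$. On this set $q_{l+2}=-k_{l+1}$.

The tensor $\EE F_\mu$ is deterministic, so its norm is attained by deterministic unit vectors $\phi_I$, $I\in\cP$. Let $X$ be the vector in leg $l+1$ obtained by pairing $\uu_{\cP''}F^{l+1}$ with them. With $\cdot$ the bilinear pairing of coordinates,
\[
\|\EE F_\mu\|_\cP=\Big|\sum_{N_{l+2}}\ \sum_{\mu'+\mu''=\mu}\EE\big[X_{\mu'}\cdot(\Delta_{N_{l+2}}y_{l+1})_{\mu''}\big]\Big| .
\]
The second factor has mean zero with respect to the variables $\uu_{S_{N_{l+2}}}Z_j$. This follows from Lemma~\ref{lem:poincare} if $N_{l+2}\ge2nM$, and from \eqref{eq:centred} otherwise. Apply Lemma~\ref{lem:gauss}(iii) in these variables. One derivative falls on $y_{l+1}$. The other falls on some $y_a$ with $a\ge l+2$, which we move to leg $l+2$.

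Let $F^{l+1,a}$ be the resulting tensor with legs $0,\dots,l+2$, localised to $q_{l+3}\sim N_{l+3}$. The contribution of the letter $j$ is a sum of pairings of a coefficient of $F^{l+1,a}$ with the $\phi_I$ and, on the legs $l+1$ and $l+2$, with
\[
\big((Dy_{l+1})_{\mu_1}\otimes(Dy_a)_{\mu_2}\big)V_{j,N_{l+2}}.
\]
The three multi-indices add up to $\mu-2\epsilon_j$. The $\ell^2$ norm of this last tensor is at most $\|(Dy_{l+1})_{\mu_1}\|\|(Dy_a)_{\mu_2}\|\|V_{j,N_{l+2}}\|_{\mathrm{HS}}$. The first factor is evaluated at the interpolated noise, which has the same law. H\"older's inequality and \eqref{eq:sums} now give
\[
\sideset{}{'}\sum_\mu w^\mu\|\EE F_\mu\|_\cP\le\Theta\sum_{a,N_{l+2},N_{l+3}}N_{l+2}^{d/2-2\gamma}\,\nn{F^{l+1,a}}_{\cP''}\nn{Dy_{l+1}}\nn{Dy_a}.
\]
Here $N_{l+1}=1$, and $\gamma_{l+2}=2\gamma-d/2$ for the partition $\cP''$. The induction hypothesis for $l+2$ completes the proof of \eqref{eq:claim}.

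\medskip\noindent
\emph{Step 4: a constant argument.} Suppose that one of $y_{l+1},\dots,y_r$ is replaced by $e_\xi$. We prove \eqref{eq:claim}, with $L^C$ in place of the missing factor, by a second downward induction. If $N_{l+1}\ge8nML$, then $F$ has frequency above $N_{l+1}/4$, and it vanishes if no field is left. We apply \eqref{eq:poincare} with $N=N_{l+1}/2$. Only the term with free letters occurs, the derivative never falls on $e_\xi$, and we conclude as in Step 3. If $N_{l+1}<8nML$, we move $e_\xi$ to leg $l+1$ and use \eqref{eq:claim} for $l+1$. This costs $N_{l+1}^\gamma\le\Theta L^C$.
\end{proof}

\subsubsection*{Doubling the order}

Let $v=\sum_{l\ge1}v_l$ be the formal solution of $v=f+\cB(v)$, sorted by the degree in $f$. The $v_l$ are fields. Let
\[
A=D\cB(v)=\sum_{l\ge1}A_l,\qquad\text{so that}\qquad Dv=(1-A)^{-1}.
\]
Note that $A_l$ depends only on $v_1,\dots,v_l$, and $Dv_{l+1}$ only on $A_1,\dots,A_l$. Using Proposition~\ref{prop:linear} once for each degree would lose a factor $\Theta^n$. The next result loses only $\Theta$.

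\begin{proposition}\label{prop:double}
Let $n$ be even. If $\sum_{l\le n/2}\nn{A_l}\le1/2$, then $\sum_{l\le n}\big(\nn{A_l}+\nn{Dv_l}\big)\le\Theta$.
\end{proposition}

\begin{proof}
Throughout we discard the terms of a field that have degree larger than $n$. Write $v=\underline v+y$, where $\underline v$ collects the degrees up to $n/2$. The Neumann series gives $\nn{D\underline v}\le2$. Terms that are quadratic in $y$ are discarded, so
\[
y=h+\underline Ay,\qquad\underline A=D\cB(\underline v),
\]
where $h$ is the part of $\cB(\underline v)$ with degrees in $(n/2,n]$. Proposition~\ref{prop:linear} gives $\nn{Dh}\le\Theta$.

Let $\psi$ be any sum of fields with degrees in $(n/2,n]$. Only the terms $A_1,\dots,A_{n/2}$ of $\underline A$ contribute to $\underline A\psi$, so that
\begin{align}\label{eq:half}
\nn{\underline A\psi}_\cH\le\tfrac12\nn\psi_\cH .
\end{align}
Next, $D(\underline A\psi)=\underline A\,D\psi+D^2\cB(\underline v)[\psi,D\underline v]$. In the second term we split $\psi=(1-P_L)\psi+P_L\psi$ and expand $P_L\psi$ in the basis $(e_\xi)$. The last two assertions of Proposition~\ref{prop:linear} yield
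\[
\nn{D(\underline A\psi)}\le\big(\tfrac12+\Theta L^{-\delta/2}\big)\nn{D\psi}+\Theta L^C\nn{P_L\psi}_\cH .
\]
We choose $L$ of the size $(4\Theta)^{2/\delta}$ and write $P=P_L$. With a new $\Theta$ we obtain
\begin{align}\label{eq:compact}
\nn{D(\underline A\psi)}\le\tfrac34\nn{D\psi}+\Theta\nn{P\psi}_\cH .
\end{align}

It remains to bound $Py$. For this we first solve the equation without its low frequencies. Define $\psi$ degree by degree, and then $h'$, by
\[
\psi=(1-P)(h+\underline A\psi),\qquad h'=P(h+\underline A\psi).
\]
The norms $\nn{D\psi}$ and $\nn{Dy}$ are finite, by Proposition~\ref{prop:linear} and induction on the degree. Since $P\psi=0$, \eqref{eq:compact} gives $\nn{D\psi}\le4\nn{Dh}$ and then $\nn{Dh'}\le4\nn{Dh}$. Since $h'=Ph'$, Lemma~\ref{lem:field} gives $\nn{h'}_\cH\le\Theta$. Now
\[
y-\psi=h'+\underline A(y-\psi),
\]
and the Neumann series together with \eqref{eq:half} shows that $\nn{Py}_\cH\le\nn{y-\psi}_\cH\le\Theta$. Applying \eqref{eq:compact} to $y$ itself gives $\nn{Dy}\le\Theta$. The bound on $A_1,\dots,A_n$ follows from \eqref{eq:linear}.
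\end{proof}

\subsubsection*{The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell_0\geq4$ be large. At the level $\ell\ge\ell_0$ we use
\[
n=2^{\ell+1},\qquad M=2^{\ell^3},\qquad\text{so that}\qquad\Theta\le e^{C\ell^3}.
\]
We start from the weights $w^{\ell_0}_j=C_w2^{\kappa|j|}$. Given $w^\ell$, let $w_j=w_j^\ell$ if $j$ is frozen at the level $\ell$, let $w_j=n^{-4}w^\ell_j$ if it is free, and set
\[
w^{\ell+1}=(1-\ell^{-2})\,w .
\]
The letter $j$ is free only while $\ell^3\le|j|$. Hence we can choose $C_w$, depending only on $\kappa$, so that for all $\ell$ and $j$
\begin{align}\label{eq:weights}
w^\ell_j\ge\tfrac12C_w\,2^{\kappa|j|-8|j|^{2/3}}\ge2^{1+\kappa|j|/2}.
\end{align}
Consider the random variables
\[
X_\ell=\sum_{|\mu|\le2^\ell}(w^\ell)^\mu\|A_\mu\|,\qquad Y_\ell=\sum_{2^\ell<|\mu|\le2^{\ell+1}}(w^{\ell+1})^\mu\big(\|A_\mu\|+\|v_\mu\|_{C(\TT;H^s)}\big)
\]
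and the events $G_{\ell_0}=\{X_{\ell_0}\le1/8\}$ and $G_{\ell+1}=G_\ell\cap\{Y_\ell\le2^{-\ell}\}$. The weights decrease with $\ell$, so $X_\ell\le1/4$ on $G_\ell$.

\medskip\noindent
\emph{The first level.} Apply Proposition~\ref{prop:linear} with $M=1$, once for each degree up to $2^{\ell_0}$. This gives $\EE X_{\ell_0}\le C(\ell_0)T^\delta$. By Lemma~\ref{lem:field}, the sum of $(w^{\ell_0})^\mu\|v_\mu\|_{C(\TT;H^s)}$ over $|\mu|\le2^{\ell_0}$ is almost surely finite.

\medskip\noindent
\emph{From one level to the next.} We show that
\begin{align}\label{eq:step}
\PP(G_\ell\setminus G_{\ell+1})\lesssim2^{-\ell}.
\end{align}
By Lemma~\ref{lem:split} the sum in \eqref{eq:frozen} has expectation $\lesssim M^d$, so \eqref{eq:frozen} fails with probability $\lesssim1/M$. The part of $G_\ell$ on which the conditional probability of $G_\ell$, given the frozen letters, is less than $1/n$ has probability at most $1/n$. We may therefore condition on frozen values that satisfy \eqref{eq:frozen} and for which $\PP(G_\ell)\ge1/n$.

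We verify the hypothesis of Proposition~\ref{prop:double} for the weights $w$. The $A_\mu$ without free letters are now deterministic. They contribute at most $1/4$, because $X_\ell\le1/4$ with positive probability. Suppose that $\mu$ has $h\ge1$ free letters, counted with multiplicity. By Markov's inequality,
\[
\PP\big(\|A_\mu\|\le2n\,\EE[\uu_{G_\ell}\|A_\mu\|]\big)\ge\PP(G_\ell)-\frac1{2n}\geq\frac1{2n}.
\]
The exponent $\varrho=2n/|\mu|$ satisfies $\varrho h\le2n$. Lemma~\ref{lem:gauss}(iv) thus gives, for large $\ell_0$,
\[
\|A_\mu\|_{L^\varrho}\le(Cn^3)^h\,\EE[\uu_{G_\ell}\|A_\mu\|]\le n^{4h}\,\EE[\uu_{G_\ell}\|A_\mu\|].
\]
Since $w^\mu=n^{-4h}(w^\ell)^\mu$, these terms contribute at most $\EE[\uu_{G_\ell}X_\ell]\le1/4$.

Proposition~\ref{prop:double} and Lemma~\ref{lem:field} now give
\[
\EE Y_\ell\le(1-\ell^{-2})^{2^\ell}e^{C\ell^3}\le4^{-\ell},
\]
again for large $\ell_0$. Markov's inequality proves \eqref{eq:step}.

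\medskip\noindent
\emph{Conclusion.} The event $\bigcap_\ell G_\ell$ has probability at least $1-C2^{-\ell_0}-C(\ell_0)T^\delta$. On it, by \eqref{eq:weights}, almost surely
\begin{align}\label{eq:fine}
\sum_\mu\prod_j2^{(1+\kappa|j|/2)\mu_j}\,\|v_\mu\|_{C(\TT;H^s)}<\infty .
\end{align}
We take first $\ell_0$ large and then $T$ small. It follows that almost surely \eqref{eq:fine} holds for some $T\in\{1,\frac12,\frac13,\dots\}$.

The terms of degree one show that $\sum_hZ_{(i,h)}$ converges to $\Delta_{2^i}Z$ uniformly in time. On $[0,T]$ the coefficients of Definition~\ref{def:expansion} are multilinear expressions in the $\Delta_NZ$ that are continuous for the uniform norm. They are therefore obtained from the $v_\mu$ by summing over the second entries of the letters and applying the isometry $e^{-\ii t\omega(D)}$. Recalling our convention on $\lambda$, we see that \eqref{eq:fine} implies \eqref{eq:theorem} with $\rho=\kappa/2$.

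If $\mu$ involves only blocks $N\le J$, then $u_\mu$ has frequencies $|k|\le|\mu|J$. Because of the factor $2^{|\mu|}$ in \eqref{eq:theorem}, the sum of these terms converges absolutely in $C([0,T];H^{s'})$ for every $s'$. For $s'>d/2$ the $\cN_r$ are bounded multilinear maps on $H^{s'}$. So this sum solves the truncated equation, and by uniqueness it is $u^J$. Every other term has a weight of at least $J^\rho$ in \eqref{eq:theorem}, which gives the rate of convergence.
\end{proof}

\begin{remark}
The limit does not depend on the sharp cut-off. Regularise the datum and the noise by Fourier multipliers that are bounded by $1$ and tend to $1$ pointwise. Then each $u_\mu$ converges, and all bounds above are uniform in the multiplier. Given $\eta>0$, there is thus a deterministic $T>0$ with the following property for every $\varepsilon>0$. For all multipliers far enough in the sequence, with probability at least $1-\eta$, the regularised solution exists on $[0,T]$ and is within $\varepsilon$ of $u$ in $C([0,T];H^s)$.
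\end{remark}

\section{Verifying the vertex condition}\label{sec:examples}

An equation of \emph{Schr\"odinger type} is a scalar equation \eqref{eq:intro} with circular data and noise whose nonlinearity is a real linear combination of terms
\[
\cN_r(u)_{\eta_0}=\sum_{\eta_0=\eta_1-\eta_2+\dots+\eta_r}m_r(\eta_0,\dots,\eta_r)\,u_{\eta_1}\overline{u_{\eta_2}}\cdots u_{\eta_r},\qquad r=3,5,\dots,p.
\]
Two indices of opposite parity with the same frequency form a \emph{pair}. Following \cite{DNY24,DNY22}, we call $m_r$ \emph{simple} if it vanishes whenever there is a pair whose frequency is not shared by a third index. This is the form that renormalisation takes here. For instance, $(|u|^2-2\av|u|^2)u$ is simple, where $\av$ is the spatial mean.

We regard such an equation as a system for $(u,\bar u)$ with charges $\pm1\in\ZZ$. Each leg then has a sign $\varepsilon_a$ and a frequency $\eta_a=\pm k_a$, with $\sum_a\varepsilon_a\eta_a=0$ and $\Omega=\sum_a\varepsilon_a\omega(\eta_a)$. A pair consists of two legs with opposite signs and equal $\eta$.

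\begin{theorem}\label{thm:examples}
Suppose that Assumption~\ref{ass:main} holds. In each of the following cases the vertex condition holds with $\beta=d/2-\sigma$ for all $0\le\sigma<\sigma_*$. Theorem~\ref{thm:main} thus applies whenever $\alpha-d/2>-\sigma_*$.
\begin{enumerate}[(a)]
\item The equation is of Schr\"odinger type with simple symbols, $\omega(k)=\sum_i\theta_ik_i^2$ with $\theta_i\in\RR\setminus\{0\}$, and $\sigma_*=\min\{\frac1{p-1},\frac d4\}$.
\item The equation is of Schr\"odinger type with simple symbols, and $\omega=\omega_0+O(1)$, where $\omega_0\in C^2(\RR^d)$ satisfies $c\jb\eta^{\fa-2}\le\nabla^2\omega_0(\eta)\le C\jb\eta^{\fa-2}$ for some $\fa>1$ and $c>0$. Here $\sigma_*=\frac{\min\{\fa-1,1\}}{2(p-1)}$.
\item The dispersion relation is $\omega_{(k,\iota)}=\mathsf v_\iota|k|+O(1)$, the symbol $m_r$ vanishes unless the speeds $|\mathsf v_{\iota_0}|,\dots,|\mathsf v_{\iota_r}|$ are distinct, and $\sigma_*=\frac1{2(p-1)}$.
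\end{enumerate}
\end{theorem}

Case (b) contains $\omega=|k|^\fa$ for every $\fa>1$. A basic example for (c) is the three-wave system with nonlinearity $(u^2u^3,\,u^1\overline{u^3},\,u^1\overline{u^2})$, charges $(2,1,1)$ and independent circular components of the noise. For it we reach every regularity above $-1/2$.

\begin{proof}
Fix $r$, $\cP$, $\tau$, the components, and a dyadic piece $\uu_{\mathbf N}$. Let $N_*=\max_aN_a$. It suffices to bound the corresponding part of \eqref{eq:vertex} by $N_*^{-c}$ for some $c>0$, and we may assume $N_*>1$. Write $\beta_a=d/2-\sigma_a$. Thus $\sigma_a=2\sigma$ for the second element of a loop and $\sigma_a=\sigma$ otherwise. The first element of a loop has $q_a=0$, so
\begin{align}\label{eq:total}
\prod_aN_a^{\sigma_a}\le N_*^{(p-1)\sigma}.
\end{align}

Distribute the blocks over two sides, with $I_0$ and $I_1$ on different sides. Then $\|\cdot\|_\cP$ is at most the operator norm from one side to the other, which we estimate by Schur's test. We call $q_{a_1},\dots,q_{a_h}$ the \emph{variables} of the block $\{a_0<a_1<\dots<a_h\}$. Given the frequencies on one side, those on the other side are determined by its variables. Changing only $q_{a_i}$ moves only the two legs $a_{i-1}$ and $a_i$.

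Say that a block \emph{gains} $\Gamma$ if the following holds for some set $V$ of its variables. Once the other side and all remaining variables on its own side are fixed, the conditions $m_r\neq0$ and $|\Omega-\tau|\le1$ leave $\lesssim_\varepsilon\Gamma^{-1}\prod_{q_a\in V}N_a^{d+\varepsilon}$ choices. Every block gains $1$, and any two blocks can be put on different sides. If two different blocks gain $\Gamma$ and $\Gamma'$, the dyadic piece is therefore
\begin{align}\label{eq:schur}
\lesssim_\varepsilon(\Gamma\Gamma')^{-1/2}\prod_aN_a^{\sigma_a+\varepsilon}.
\end{align}

\medskip\noindent
\emph{Case (c).} Vary a variable of size $N_*$. Up to a constant and a bounded error, $\Omega$ is a function $\phi(\eta)=\mathsf v|\eta|+\mathsf v'|\eta-\zeta|$ with $|\mathsf v|>|\mathsf v'|$, and $\eta$ ranges over a ball of radius $N_*$. The function $\phi$ is Lipschitz, and it is monotone with slope at least $|\mathsf v|-|\mathsf v'|$ along the rays from the origin. The set in the ball where $\phi$ is within $O(1)$ of a given value thus has volume $\lesssim N_*^{d-1}$. The same bound follows for the number of its lattice points. The block gains $N_*$, and \eqref{eq:total} and \eqref{eq:schur} give the claim.

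\medskip\noindent
\emph{Case (b).} Put $\vartheta=\min\{\fa-1,1\}$ and again vary a variable of size $N_*$. One of the two moving legs has a frequency $|\eta|\le2N_*$. If their signs agree, we have to consider $\phi(\eta)=\omega_0(\eta)+\omega_0(\zeta-\eta)$. Since $\partial_1^2\phi\gtrsim N_*^{\vartheta-1}$, each line in the first coordinate direction contains $\lesssim N_*^{(1-\vartheta)/2}$ solutions.

If the signs differ, then $\phi(\eta)=\omega_0(\eta+\zeta)-\omega_0(\eta)$. For $\zeta=0$ the legs form a pair. By simplicity $\eta$ is then one of the fixed frequencies, which leaves $O(1)$ choices. For $\zeta\neq0$ we have $\nabla\phi=H\zeta$, where $H=\int_0^1\nabla^2\omega_0(\eta+t\zeta)\dd t$. The eigenvalues of $H$ are comparable to each other. Integrating over the first unit of length of the segment shows that they are $\gtrsim N_*^{\vartheta-1}/|\zeta|$. Choose a lattice vector of bounded length whose direction is sufficiently close to that of $\zeta$. The derivative of $\phi$ along it is $\gtrsim N_*^{\vartheta-1}$, so each of the $\lesssim N_*^{d-1}$ lattice lines in this direction contains $\lesssim N_*^{1-\vartheta}$ solutions. In all cases the block gains $N_*^\vartheta$, which gives the claim.

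\medskip\noindent
\emph{Case (a): the counts.} A single variable of size $N$ gains $N$. Indeed, unless the two moving legs form a pair, $\Omega$ is a polynomial of degree one or two in some coordinate, with leading coefficient of modulus $\gtrsim1$. A pair leaves $O(1)$ choices, as before.

We claim that two consecutive variables $q,q'$ of sizes $N,N'$ gain $NN'$. They move three legs, whose frequencies are $\pm q$, $\pm(q-q')$ and $\pm q'$ up to constants. We use the following fact. Consider an ellipse or a non-degenerate hyperbola whose equation has integer coefficients, and whose quadratic part is a multiple of $X^2-XY+Y^2$ or a product of two integer linear forms, with bounded coefficients. Then it has $\lesssim_\varepsilon R^\varepsilon$ integer points in $[-R,R]^2$. Indeed, three such points are not collinear, so by Cramer's rule they force the remaining coefficients to be at most $R^C$. The divisor bound in $\ZZ[e^{2\pi\ii/3}]$ or in $\ZZ$ then applies.

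If the three signs agree, we fix all coordinates of $q,q'$ except the first. The first coordinates lie on $O(1)$ such ellipses or single points, and we get $\lesssim(NN')^{d-1+\varepsilon}$ solutions. Otherwise label the moving frequencies so that $\eta+\eta'-\eta''=\zeta$ is fixed. Then
\[
\omega(\eta)+\omega(\eta')-\omega(\eta'')=\omega(\zeta)-2\sum_i\theta_iX_iY_i,\qquad X=\eta-\zeta,\quad Y=\eta'-\zeta .
\]
If $X_iY_i\neq0$ for some $i$, we fix the other coordinates and obtain the same bound from $O(1)$ hyperbolas. If $X=0$ or $Y=0$, two of the legs form a pair and the third is fixed, so simplicity leaves $O(1)$ solutions. In the remaining case $X_iY_i=0$ for all $i$ while $X,Y\neq0$. Then $d\ge2$, and each of $X$ and $Y$ vanishes in some coordinate. Each equation $X_i=0$ or $Y_i=0$ has $\lesssim\max\{N,N'\}$ solutions $(q_i,q_i')$, and for at least one of $X,Y$ it has $\lesssim\min\{N,N'\}$. This gives $\lesssim\min\{N,N'\}\max\{N,N'\}^{d-1}\le(NN')^{d-1}$ solutions and proves the claim.

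\medskip\noindent
\emph{Case (a): the exponents.} For a block $I$ let $\Gamma(I)$ be the largest product of the sizes of two consecutive variables. If there is only one variable, let it be its size, and if there is none, let it be $1$. Then $I$ gains $\Gamma(I)$. A loop has total charge zero and hence an even number of elements. Grouping the variables in twos, we find
\[
\prod_{a\in I,\,a\geq 2}N_a^{\sigma_a}\le\Gamma(I)^{\sigma e(I)},\qquad e(I)=\begin{cases}\lfloor|I|/2\rfloor&\text{if }I\in\{I_0,I_1\},\\|I|/2+1&\text{if $I$ is a loop.}\end{cases}
\]
We have $\sum_Ie(I)\le p-1$. Unless $\{2,\dots,p\}$ is a loop, we also have $e(I)\le(p-1)/2$ for all $I$. If $\Gamma\geq\Gamma'$ are the two largest gains, it follows that $\prod_aN_a^{\sigma_a}\le(\Gamma\Gamma')^{\sigma(p-1)/2}$. As $\Gamma\ge N_*$ and $\sigma(p-1)<1$, \eqref{eq:schur} gives the claim.

Suppose finally that $\{2,\dots,p\}$ is a loop, and put it on the side of leg $1$. The legs $0$ and $1$ form a pair. By simplicity, some leg of the loop has its frequency fixed by $\eta_0$. This fixes the difference of two consecutive variables, or the first or the last variable. Eliminate the larger of the two, or the fixed one, and call its size $Q$. The other $p-3$ variables move the remaining legs in the same way as before. Let $\Gamma$ be formed from their sizes. The loop gains $Q^d\Gamma$, while
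\[
\prod_aN_a^{\sigma_a}\le\big(Q^2\Gamma^{(p-1)/2}\big)^\sigma,\qquad N_*\le Q\Gamma .
\]
Since $4\sigma<d$ and $\sigma(p-1)<1$, \eqref{eq:schur} again gives the claim.
\end{proof}

We close with the usual Wick ordering, which reduces to simple symbols by the gauge transform of \cite{DNY24,DNY22}. Define polynomials $H^{a,a'}_c(u)$ by
\[
e^{zu+z'\bar u-czz'}=\sum_{a,a'}\frac{z^az'^{a'}}{a!\,a'!}H^{a,a'}_c(u).
\]
For $p=2l+1$, the Wick ordering of $|u|^{p-1}u$ with variance $c$ is $H^{l+1,l}_c(u)$.

\begin{corollary}\label{cor:wick}
Let $\omega$ be tame and as in (a) or (b), and let $u(0)$ be circular and as in Assumption~\ref{ass:main}(i), with $\alpha-d/2>-\sigma_*$. Let $u^J$ solve
\[
\ii\partial_tu^J=\omega(D)u^J\pm H^{l+1,l}_{c_J}(u^J),\qquad u^J(0)=\sum_{N\le J}\Delta_Nu(0),\qquad c_J=\EE\av|u^J(0)|^2,
\]
and put $\varphi_J(t)=\pm(l+1)\int_0^t\av H^{l,l}_{c_J}(u^J)\dd t'$. Then for every $s<\alpha-d/2$ there is almost surely a time $T>0$ such that all $u^J$ exist on $[0,T]$ and $e^{\ii\varphi_J}u^J$ converges in $C([0,T];H^s)$. For $p=3$ the sequence $u^J$ itself converges.
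\end{corollary}

\begin{proof}
Write $\fm=\av|u|^2$ and
\[
\cN_{2a+1}(u)=H^{a+1,a}_\fm(u)-u\av\big[(\partial_uH^{a+1,a}_c)(u)|_{c=\fm}\big]=H^{a+1,a}_\fm(u)-(a+1)\,u\av H^{a,a}_\fm(u).
\]
The symbol is a linear combination of indicators of linear subspaces, so it is bounded and tame. It is also simple. The monomials that contain $u_\eta$ and $\overline{u_\eta}$ exactly once each, with $\eta\ne\eta_0$, are extracted by $\partial^2/\partial u_\eta\partial\overline{u_\eta}$ at $u_\eta=\overline{u_\eta}=0$. On each $H_\fm$ this gives $\partial_u\partial_{\bar u}H+\partial_cH=0$. The monomials that contain $u_{\eta_0}$ once and do not contain $\overline{u_{\eta_0}}$ are extracted by $\partial/\partial u_{\eta_0}$ at $u_{\eta_0}=\overline{u_{\eta_0}}=0$. Here the two terms of $\cN_{2a+1}$ cancel.

Now expand $H_{c_J}$ in powers of $\fm-c_J$ and note that $\cN_1=0$. We find that $e^{\ii\varphi_J}u^J$ solves the equation with nonlinearity $\sum_{r\geq 3}\lambda_r\cN_r$, where $\lambda_r$ is a constant multiple of $(\fm-c_J)^{(p-r)/2}$. Conversely, a smooth solution of that equation gives $u^J$. Both equations conserve $\fm$, since their nonlinearities are real multiples of $u$. As $\alpha>d/4$, the sequence $\av|u^J(0)|^2-c_J$ is an $L^2$-bounded martingale and converges almost surely. The coefficients $\lambda_r$ therefore converge. The claim follows from Theorems~\ref{thm:main} and~\ref{thm:examples}, applied for all integers $\Lambda$, because the series there converges uniformly in $\lambda$. For $p=3$ we have $\varphi_J=\pm2t(\fm-c_J)$, which converges.
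\end{proof}

\begin{remark}
For $\omega=|k|^2$ it is shown in \cite{DNY22} that the Wick ordered solutions converge without the phase also for $p\ge5$. We have not derived this from the vertex condition.
\end{remark}

\end{document}
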